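# On the Geometry of Sub-Gaussian Comparison: Convex Domination with Constant √3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every 1-sub-Gaussian random vector, in any dimension, is dominated in the convex order by $\sqrt3$ times a standard Gaussian vector. Equivalently, every such vector is the posterior mean of a $\mathrm N(0,3I)$ parameter in some experiment. Domination with some universal constant is a theorem of van Handel, and the bound $\pi/\sqrt2\approx2.221$ was recently put forward as a consequence of a conjecture. Our bound is smaller and unconditional. The proof writes the comparison as an inner product and studies a reversible random walk on the cells of a multinomial probit model. Log-concavity of the cell probabilities limits the information that the walk retains about its starting point, and this confines all sub-Gaussian vectors to an explicit ellipsoid. No chaining or tensorization is used. For laws with enough symmetry we obtain the constant $\sqrt2$.

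**Keywords:** Convex order; Gaussian width; Hilbert spaces; Multinomial probit; Sub-Gaussian vectors.

## 1 Introduction

A random vector $X$ in $\mathbb R^d$ is called 1-sub-Gaussian if

$$E\,e^{\theta^{\mathrm T}X}\le e^{|\theta|^2/2},\qquad \theta\in\mathbb R^d. \tag{1}$$

How far this condition on linear functions controls nonlinear ones is a long-studied question. The majorizing measure theorem (Fernique, 1975; Talagrand, 1987) implies that $E\sup_{y\in T}y^{\mathrm T}X\le C\,E\sup_{y\in T}y^{\mathrm T}G$ for every set $T$, where $G\sim\mathrm N(0,I)$ and $C$ is universal. Building on a tensorization argument of Liu (2025), van Handel (2025) extended this comparison to all convex functions. Thus there is a smallest finite constant $\kappa$ such that

$$E\,\varphi(X)\le E\,\varphi(\kappa G) \tag{2}$$

for every dimension, every $X$ satisfying (1), and every convex $\varphi$.

The size of $\kappa$ has since received attention. In dimension one the best constant is $\sqrt{\pi/2}$ (Zhang, 2026; see Davis and Power, 2026, for a normalization by tails). Zadik (2026) proved the majorizing measure theorem through Bayesian estimation in Gaussian noise. The recent preprint *Information, Estimation and the Sub-Gaussian Comparison Theorem* (2026) studies (2) by means of Bayes risks. It lists the best constants as an open question, and states a conjecture which would give $\kappa\le\pi/\sqrt2$.

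Here we establish that bound without the conjecture, and go below it.

**Theorem 1.** *If $X$ satisfies (1), then for every convex $\varphi:\mathbb R^d\to\mathbb R$,*

$$E\,\varphi(X)\le E\,\varphi(\sqrt3\,G).$$

Our argument is geometric. A piecewise linear convex function, together with $X$, determines a partition of Gaussian space into convex cells. The cells carry a random walk, and the generator of the walk defines a pair of dual norms. The Gaussian side of (2) gives one of these norms exactly, and condition (1) bounds the other. The following simple case will accompany the construction.

**Fair sign toy example.** Let $X=\pm1$ with equal probabilities, so that (1) holds. Taking $\varphi(x)=|x|$ in (2) gives $1\le\kappa\sqrt{2/\pi}$, and hence $\kappa\ge\sqrt{\pi/2}\approx1.253$.

Section 2 builds the geometry and states the four propositions behind Theorem 1. Section 3 gives extensions, Section 4 applies the theorem to suprema and random matrices, and Section 5 discusses what remains open. All proofs are in the supplementary materials at the end.

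## 2 Probit geometry

### 2.1 From convex functions to inner products

Consider $\varphi(g)=\max_{i\le n}(y_i^{\mathrm T}g-b_i)$, and let $J$ be the first index attaining the maximum at $g=X$. Put $q_i=P(J=i)$, discard indices with $q_i=0$, and put $x_i=E(X\mid J=i)$. We work in the Hilbert space of arrays $f=(f_1,\dots,f_n)$, with $f_i\in\mathbb R^d$, under the inner product

$$\langle f,f'\rangle=\sum_i q_i\,f_i^{\mathrm T}f_i',$$

and write $\|\cdot\|$ for its norm. Then

$$E\,\varphi(X)=\langle x,y\rangle-\sum_iq_ib_i. \tag{3}$$

Now let $C_1,\dots,C_n$ partition $\mathbb R^d$, up to null sets, with $P(G\in C_i)=q_i$, and let $a_i=E(G\mid G\in C_i)$. Using the $i$th affine function on the $i$th cell gives

$$E\,\varphi(cG)\ge c\,\langle a,y\rangle-\sum_iq_ib_i,\qquad c>0. \tag{4}$$

It therefore suffices to find a partition for which $\langle x,y\rangle\le\sqrt3\,\langle a,y\rangle$.

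Throughout this section $n\ge2$, all $q_i$ are positive, and $y_1,\dots,y_n$ are linearly independent. The last assumption will be removed by adding coordinates.

### 2.2 Cells and the walk between them

Define

$$\Psi(h)=E\max_i\,(y_i^{\mathrm T}G+h_i),\qquad h\in\mathbb R^n.$$

Its gradient is the vector of choice probabilities in a multinomial probit model with intercepts $h$.

**Proposition 1.** *The function $\Psi$ is smooth and convex. Its Hessian has negative off-diagonal entries and zero row sums. The map $\nabla\Psi$ is a diffeomorphism from $\{h:\sum_ih_i=0\}$ onto the set of positive probability vectors.*

These facts are familiar in discrete choice theory (Hofbauer and Sandholm, 2002) and in semi-discrete optimal transport (Aurenhammer et al., 1998; Kitagawa et al., 2019). Write $h(p)$ for the inverse of $\nabla\Psi$, and set $u=h(q)$. Our partition consists of the convex cells

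$$C_i=\{g:\ y_i^{\mathrm T}g+u_i\ge y_j^{\mathrm T}g+u_j\ \text{ for all } j\},$$

which satisfy $P(G\in C_i)=q_i$. With $a_i=E(G\mid G\in C_i)$, we call $w=\langle a,y\rangle$ the *width*.

**Definition 1 (Cell walk).** Let $A=\operatorname{diag}(q)^{-1}\nabla^2\Psi(u)$. The cell walk is the Markov chain on $\{1,\dots,n\}$ with transition matrices $K_t=e^{-tA}$, for $t\ge0$.

Matrices act on arrays by $(Af)_i=\sum_jA_{ij}f_j$. By Proposition 1, $A$ is self-adjoint and nonnegative for $\langle\cdot,\cdot\rangle$, and its kernel consists of the constant arrays. The walk is reversible with stationary law $q$, and $K_t$ has positive entries for $t>0$.

What makes this walk useful is the way the cells respond to a shift of the Gaussian. Write $\mathrm{KL}(p,q)=\sum_ip_i\log(p_i/q_i)$.

**Proposition 2.** *We have*

$$Ay=a,\qquad\text{and hence}\qquad w=\langle y,Ay\rangle. \tag{5}$$

*Further, let $z\in\mathbb R^d$, $p_i=P(G+z\in C_i)$, and $m=\sum_ip_ia_i$. Then*

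$$\mathrm{KL}(p,q)+\tfrac12|m|^2\le m^{\mathrm T}z. \tag{6}$$

Equation (5) says that the width is the Dirichlet energy of $y$. Inequality (6) is the only place where convexity of the cells is used.

### 2.3 Information along the walk

Start the walk from the prior $q$, and suppose it is observed in state $k$ at time $t$. By reversibility, the posterior law of its starting point is $p_t^k=K_t(k,\cdot)$. The mutual information between the two states is thus

$$\mathcal I(t)=\sum_kq_k\,\mathrm{KL}(p_t^k,q).$$

The next result is the main step of the paper.

**Proposition 3.** *The cell walk satisfies*

$$\int_0^\infty\mathcal I(t)\,\mathrm dt\le\frac34\,w. \tag{7}$$

The bound involves neither the dimension nor the number of cells. To prove it we follow a transport cost between posterior and prior. This cost is nonnegative and its average is at most $w$, while (6) bounds its rate of decrease from below. Differentiating a transport cost along a Markov semigroup is an idea of Otto and Villani (2000). Here the semigroup is generated by the Hessian of the transport problem itself.

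**Example 1 (Fair sign toy example, cont. 1).** Take $y_\pm=(\pm1,1)$ and $q=(1/2,1/2)$. The cells are half-planes, $a_\pm=(\pm\sqrt{2/\pi},0)$, and $w=\sqrt{2/\pi}$. The posterior probabilities are $(1\pm e^{-wt})/2$. Expanding the entropy in powers of $e^{-wt}$ gives

$$\int_0^\infty\mathcal I(t)\,\mathrm dt=\frac1w\sum_{j\ge1}\frac1{(2j)^2(2j-1)}=\frac{\log2-\pi^2/24}{w}\approx0.443\,w.$$

### 2.4 An ellipsoid containing all sub-Gaussian arrays

Under (1), moving the mean by a distance $r$ costs at least $r^2/2$ in relative entropy. Applied to the posteriors $p_t^k$, this turns (7) into a bound on a norm. Below, $A^{-1}$ is the inverse of $A$ on arrays with mean zero.

**Proposition 4.** *Suppose that $\sum_iq_i\exp(\theta^{\mathrm T}x_i)\le\exp(|\theta|^2/2)$ for all $\theta$. Then $\sum_iq_ix_i=0$ and*

$$\langle x,A^{-1}x\rangle\le4\int_0^\infty\mathcal I(t)\,\mathrm dt\le3w. \tag{8}$$

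*Consequently, $\langle x,y\rangle\le\sqrt3\,w$.*

By (5), the array $a$ of Gaussian cell means lies on the ellipsoid $\{f:\langle f,A^{-1}f\rangle=w\}$, and the centered version of $y$ is normal to the ellipsoid there. Proposition 4 says that dilating this ellipsoid by $\sqrt3$ captures every sub-Gaussian array. Together with (3) and (4), this leads to Theorem 1.

**Example 2 (Fair sign toy example, cont. 2).** For $x_\pm=(\pm1,0)$ we have $\langle x,y\rangle=1$. The first inequality in (8), the integral in Example 1, and the Cauchy–Schwarz inequality give the upper bound $2(\log2-\pi^2/24)^{1/2}\approx1.062$. In this case most of the loss comes from (7).

## 3 Extensions

### 3.1 Sub-Gaussian vectors as posterior means

Theorem 1 describes, up to a factor of three in the prior covariance, which laws a posterior mean can have under a Gaussian prior.

**Proposition 5.** *Let $\Sigma$ be positive semidefinite. If $\beta\sim\mathrm N(0,\Sigma)$ and $X=E(\beta\mid Z)$ for some observation $Z$, then*

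$$E\,e^{\theta^{\mathrm T}X}\le e^{\theta^{\mathrm T}\Sigma\theta/2},\qquad\theta\in\mathbb R^d. \tag{9}$$

*Conversely, if $X$ satisfies (9), then it can be coupled with $\beta\sim\mathrm N(0,3\Sigma)$ so that $X=E(\beta\mid X)$.*

### 3.2 Symmetric laws

When symmetry forces $E(G\mid X)$ to be collinear with $X$, a single inner product decides the comparison. A filtering argument then gives a smaller constant.

**Proposition 6.** *Every $X$ satisfying (1) can be coupled with $G\sim\mathrm N(0,I)$ so that $E\,G^{\mathrm T}X\ge E|X|^2/\sqrt2$. Suppose in addition that $X$ is uniform on the orbit of a point $x_0\ne0$ under a closed group of orthogonal matrices, and that the stabilizer of $x_0$ fixes only multiples of $x_0$. Then $E\,\varphi(X)\le E\,\varphi(\sqrt2\,G)$ for every convex $\varphi$.*

After scaling so that (1) holds, the second statement covers the vertices of a regular simplex, Haar orthogonal matrices, and centered random permutation matrices.

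## 4 Example: Suprema and matrices with dependent entries

Applying Theorem 1 to the support function of a bounded set $T\subset\mathbb R^d$ gives Talagrand's comparison for linear processes with an explicit constant:

$$E\sup_{y\in T}y^{\mathrm T}X\le\sqrt3\,E\sup_{y\in T}y^{\mathrm T}G.$$

The same argument compares all moments of order at least one of any norm.

For instance, let $M$ be an $r\times s$ random matrix which satisfies (1) as a vector in $\mathbb R^{rs}$. Its entries may be dependent. A standard Gaussian matrix has expected operator norm at most $\sqrt r+\sqrt s$ (Davidson and Szarek, 2001), and hence

$$E\|M\|_{\mathrm{op}}\le\sqrt3\,(\sqrt r+\sqrt s).$$

## 5 Discussion

We have shown that the dimension-free sub-Gaussian comparison constant satisfies

$$\sqrt{\pi/2}\le\kappa\le\sqrt3.$$

This settles the question of whether $\kappa\le\pi/\sqrt2$, but it does not determine $\kappa$. Nor do we claim a proof of the conjecture from which the value $\pi/\sqrt2$ was derived. We do not know whether the constant $\sqrt2$ of Proposition 6 holds without symmetry. Any constant $c$ in place of $3/4$ in (7) would give $\kappa\le2\sqrt c$.

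The expression $\langle x,A^{-1}x\rangle$ is the squared $H^{-1}$ norm of Kipnis and Varadhan (1986). Thus (8) can also be read as a bound on the asymptotic variance of averages of $x$ along the cell walk.

Finally, Talagrand's theorem also covers processes for which only the increments are assumed sub-Gaussian. Our proof uses (1) along averages of many points, so it gives no constant in that larger setting.

## Supplementary materials

### S.1 Two standard facts

We use the following consequence of the theorem of Prékopa (1973): if $C\subset\mathbb R^d$ is convex, then $z\mapsto P(G+z\in C)$ is log-concave.

We also use the entropy form of (1). Let $\mu$ be a law satisfying (1), and let $\nu$ be a law with mean $m$. The Gibbs variational inequality gives $\theta^{\mathrm T}m\le\mathrm{KL}(\nu,\mu)+|\theta|^2/2$ for every $\theta$. Taking $\theta=m$ yields

$$|m|^2\le2\,\mathrm{KL}(\nu,\mu). \tag{10}$$

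In particular, $\mu$ has mean zero.

### S.2 Proof of Proposition 1

The function $\Psi$ is an average of convex functions. By linear independence, the variables $S_i=y_i^{\mathrm T}G$ form a nondegenerate Gaussian vector. Ties have probability zero, so dominated convergence gives

$$\partial_i\Psi(h)=P(S_j-S_i\le h_i-h_j\ \text{ for all } j\ne i).$$

The right side is a nondegenerate $(n-1)$-variate normal distribution function, evaluated at $(h_i-h_j)_{j\ne i}$. Such a function is smooth and positive, and has positive partial derivatives. Hence $\Psi$ is smooth, and $H=\nabla^2\Psi(h)$ satisfies $H_{ij}<0$ for $i\ne j$.

Since $\sum_i\partial_i\Psi=1$, the symmetric matrix $H$ has zero row sums. Therefore

$$v^{\mathrm T}Hv=\frac12\sum_{i\ne j}(-H_{ij})(v_i-v_j)^2,$$

which is positive unless $v$ is constant. On the hyperplane $\sum_ih_i=0$, the map $\nabla\Psi$ is thus injective, and it is a local diffeomorphism into the positive probability vectors.

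To see that it is onto, fix a positive probability vector $p$. Jensen's inequality gives $\Psi(h)\ge\max_ih_i$, so

$$\Psi(h)-p^{\mathrm T}h\ge(\min_ip_i)(\max_ih_i-\min_ih_i).$$

The left side therefore attains its minimum on the hyperplane. It is unchanged when a constant is added to every $h_i$, so this is a global minimum, at which $\nabla\Psi(h)=p$. ∎

### S.3 Proof of Proposition 2

Let $Y$ be the matrix with rows $y_i^{\mathrm T}$, and put $P_i(z)=P(G+z\in C_i)$. The definition of the cells and the form of the Gaussian density give

$$P_i(z)=\partial_i\Psi(u+Yz)=e^{-|z|^2/2}\,E\{e^{z^{\mathrm T}G}\,1(G\in C_i)\}. \tag{11}$$

Differentiating both expressions at $z=0$ yields $\sum_j\partial_{ij}\Psi(u)\,y_j=q_ia_i$. This is (5).

Let $\ell_i=-\log P_i$. By Prékopa's theorem, $\ell_i$ is convex. By (11), $|z|^2/2-\ell_i(z)$ is the logarithm of a Laplace transform, and so is also convex. Thus

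$$0\preceq\nabla^2\ell_i\preceq I,\qquad\nabla\ell_i(0)=-a_i.$$

The convex function $g_i(z)=\ell_i(z)+a_i^{\mathrm T}z$ is minimized at zero. Taylor's formula and the upper bound on the Hessian give the usual co-coercivity inequality,

$$g_i(0)\le g_i\{z-\nabla g_i(z)\}\le g_i(z)-\tfrac12|\nabla g_i(z)|^2.$$

Since $\ell_i(0)-\ell_i(z)=\log(p_i/q_i)$, this reads

$$\log(p_i/q_i)+\tfrac12|\nabla\ell_i(z)+a_i|^2\le a_i^{\mathrm T}z. \tag{12}$$

Next, $\sum_iP_i\equiv1$ implies $\sum_ip_i\nabla\ell_i(z)=-\sum_i\nabla P_i(z)=0$. The vectors $\nabla\ell_i(z)+a_i$ therefore have mean $m$ under $p$. Averaging (12) under $p$ and applying Jensen's inequality to the square proves (6). ∎

### S.4 Proof of Proposition 3

For a positive probability vector $p$, define

$$\Delta(p)=\sup_h\{p^{\mathrm T}(h-u)-\Psi(h)\}+\Psi(u).$$

Taking $h=u$ shows that $\Delta(p)\ge0$. A maximum is at least any weighted average, so $\Psi(h)\ge p^{\mathrm T}h$. Also, splitting the expectation over the cells gives $\Psi(u)=w+q^{\mathrm T}u$. Hence $\Delta(p)\le w+(q-p)^{\mathrm T}u$. Stationarity means that $\sum_kq_kp_t^k=q$, and so

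$$0\le\sum_kq_k\,\Delta(p_t^k)\le w,\qquad t>0. \tag{13}$$

Fix $k$ and $t>0$. By Proposition 1, the supremum defining $\Delta(p)$ is attained at $h(p)$, which is smooth in $p$. Since $\nabla\Psi\{h(p)\}=p$, the chain rule gives

$$\frac{\mathrm d}{\mathrm dt}\Delta(p_t^k)=\Big(\frac{\mathrm dp_t^k}{\mathrm dt}\Big)^{\mathrm T}\{h(p_t^k)-u\}.$$

The rows of $Y$ are linearly independent, so there is $z\in\mathbb R^d$ with $Yz=h(p_t^k)-u$. By (11), $p_t^k(i)=P(G+z\in C_i)$ for every $i$. By (5), $(AYz)_i=a_i^{\mathrm T}z$. Using $\mathrm dK_t/\mathrm dt=-K_tA$ and then (6), we obtain

$$-\frac{\mathrm d}{\mathrm dt}\Delta(p_t^k)=\sum_iK_t(k,i)\,a_i^{\mathrm T}z=(K_ta)_k^{\mathrm T}z\ \ge\ \mathrm{KL}(p_t^k,q)+\tfrac12|(K_ta)_k|^2.$$

Multiply by $q_k$, sum over $k$, and integrate over a compact subinterval of $(0,\infty)$. By (13), the left side contributes at most $w$. Letting the interval increase gives

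$$\int_0^\infty\mathcal I(t)\,\mathrm dt+\frac12\int_0^\infty\|K_ta\|^2\,\mathrm dt\le w. \tag{14}$$

Finally, (5) and the spectral theorem give

$$\int_0^\infty\|K_ta\|^2\,\mathrm dt=\int_0^\infty\langle y,A^2e^{-2tA}y\rangle\,\mathrm dt=\tfrac12\langle y,Ay\rangle=\frac w2.$$

Substituting into (14) proves (7). ∎

### S.5 Proof of Proposition 4

The argument for (10), applied on $\{1,\dots,n\}$, shows that $|\sum_ip_ix_i|^2\le2\,\mathrm{KL}(p,q)$ for every probability vector $p$. Taking $p=q$ shows that $x$ has mean zero. Taking $p=p_t^k$ and averaging over $k$ gives $\|K_tx\|^2\le2\,\mathcal I(t)$. By the spectral theorem and Proposition 3,

$$\langle x,A^{-1}x\rangle=2\int_0^\infty\|K_tx\|^2\,\mathrm dt\le4\int_0^\infty\mathcal I(t)\,\mathrm dt\le3w.$$

Since $x$ is orthogonal to the kernel of $A$, the Cauchy–Schwarz inequality and (5) give

$$\langle x,y\rangle^2\le\langle x,A^{-1}x\rangle\,\langle y,Ay\rangle\le3w^2.\qquad∎$$

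### S.6 Proof of Theorem 1

First let $\varphi(g)=\max_{i\le n}(y_i^{\mathrm T}g-b_i)$, with the $y_i$ linearly independent. Define $J$, $q$ and $x$ as in Section 2.1. If $J$ is almost surely equal to a single index $i$, then $E\,\varphi(X)=-b_i\le E\,\varphi(\sqrt3\,G)$, because both vectors are centered. Otherwise, construct the cells for the indices with $q_i>0$. Conditional Jensen's inequality and (1) give

$$\sum_iq_i\,e^{\theta^{\mathrm T}x_i}\le E\,e^{\theta^{\mathrm T}X}\le e^{|\theta|^2/2}.$$

So Proposition 4 applies, and (3) and (4) yield

$$E\,\varphi(X)=\langle x,y\rangle-\sum_iq_ib_i\le\sqrt3\,\langle a,y\rangle-\sum_iq_ib_i\le E\,\varphi(\sqrt3\,G).$$

Next let the $y_i$ be arbitrary. For $\eta>0$, define on $\mathbb R^{d+n}$ the function

$$\varphi_\eta(g,\xi)=\max_i\,(y_i^{\mathrm T}g+\eta\,\xi_i-b_i).$$

Its slopes $(y_i,\eta e_i)$ are linearly independent, and $(X,0)$ is 1-sub-Gaussian in $\mathbb R^{d+n}$. Let $G'\sim\mathrm N(0,I_n)$ be independent of $G$. By the first case,

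$$E\,\varphi(X)=E\,\varphi_\eta(X,0)\le E\,\varphi_\eta(\sqrt3\,G,\sqrt3\,G')\le E\,\varphi(\sqrt3\,G)+\sqrt3\,\eta\,E\max_iG_i'.$$

Letting $\eta\to0$ proves the claim for every maximum of finitely many affine functions.

Finally, any convex $\varphi:\mathbb R^d\to\mathbb R$ is the increasing pointwise limit of such maxima $\varphi_j$. Each $\varphi_j(X)$ is integrable, and $E\,\varphi_j(X)\le E\,\varphi(\sqrt3\,G)$. Monotone convergence completes the proof. ∎

### S.7 Proof of Proposition 5

The first statement is conditional Jensen's inequality. For the converse, (9) forces $\theta^{\mathrm T}X=0$ almost surely whenever $\Sigma\theta=0$. Thus $X$ lies in the range of $\Sigma$, where $\Sigma^{-1/2}X$ is 1-sub-Gaussian. By Theorem 1, $E\,\varphi(X)\le E\,\varphi(\beta)$ for every convex $\varphi$, with $\beta\sim\mathrm N(0,3\Sigma)$. For integrable random vectors, this ordering is equivalent to the existence of a coupling with $E(\beta\mid X)=X$ (Strassen, 1965). ∎

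### S.8 Proof of Proposition 6

Let $B$ be a standard Brownian motion in $\mathbb R^d$, independent of $X$, and let $Z_t=tX+B_t$. The posterior mean of $X$ given $(Z_s)_{s\le t}$ is $m_t=m(t,Z_t)$, where

$$m(t,z)=\frac{E\,Xe^{z^{\mathrm T}X-t|X|^2/2}}{E\,e^{z^{\mathrm T}X-t|X|^2/2}}.$$

Put $R(t)=E|X-m_t|^2$. We use two classical facts, both valid when $E|X|^2<\infty$:

- The innovation process $W_t=Z_t-\int_0^tm_s\,\mathrm ds$ is a standard Brownian motion (Fujisaki et al., 1972).
- The mutual information between $X$ and $(Z_s)_{s\le t}$ equals $\frac12\int_0^tR(s)\,\mathrm ds$ (Duncan, 1970).

Applying (10) to the posterior and taking expectations gives

$$E|X|^2-R(t)=E|m_t|^2\le\int_0^tR(s)\,\mathrm ds.$$

Multiplying by $e^{-t}$ and integrating yields $E|X|^2\le2\int_0^\infty e^{-t}R(t)\,\mathrm dt$.

The vector $G=\sqrt2\int_0^\infty e^{-t}\,\mathrm dW_t$ is standard Gaussian. Since $\mathrm dW_t=\mathrm dB_t+(X-m_t)\,\mathrm dt$,

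$$E\,G^{\mathrm T}X=\sqrt2\int_0^\infty e^{-t}R(t)\,\mathrm dt\ge E|X|^2/\sqrt2. \tag{15}$$

This proves the first statement. For the second, note that

$$r(x):=E(G\mid X=x)=\sqrt2\int_0^\infty e^{-t}\,E\{x-m(t,tx+B_t)\}\,\mathrm dt.$$

For every $O$ in the group, invariance of the law of $X$ gives $m(t,Oz)=O\,m(t,z)$, and hence $r(Ox)=O\,r(x)$. So $r(x_0)$ is fixed by the stabilizer of $x_0$, and equals $\rho x_0$ for some scalar $\rho$. It follows that $E(G\mid X)=\rho X$, and (15) gives $\rho\ge1/\sqrt2$. By Jensen's inequality,

$$E\,\varphi(X)\le E\,\varphi(G/\rho)\le E\,\varphi(\sqrt2\,G).$$

The last step holds because $c\mapsto E\,\varphi(cG)$ is even and convex, and so nondecreasing on $[0,\infty)$. ∎
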